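# Higher-rank locally symmetric metrics are strict local minimizers of volume entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The entropy rigidity conjecture predicts that a locally symmetric metric of noncompact type minimizes volume entropy among metrics of the same volume. For irreducible symmetric spaces of rank at least two, the sharp inequality was known only within the conformal class of the symmetric metric. We prove the local form of the conjecture, with rigidity, for every closed irreducible locally symmetric manifold of noncompact type and higher rank. The result holds on a full Gromov–Hausdorff neighborhood of the symmetric metric and needs no curvature bound.

## 1. Introduction

The volume entropy $h(g)$ of a closed Riemannian $n$-manifold $(N,g)$ is the exponential growth rate of the volume of balls in its universal cover. The quantity
$$\operatorname{ent}(g)=h(g)^n\operatorname{Vol}(N,g)$$
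is scale invariant. All manifolds below are connected.

Let $M=\Gamma\backslash X$ be a closed locally symmetric $n$-manifold of noncompact type. Let $g_0$ minimize $\operatorname{ent}$ among the metrics obtained by rescaling the irreducible factors of $X$. If these factors have dimensions $n_j$ and entropies $h_j$, this means that $h_j^2/n_j$ is independent of $j$. Put $h_0=h(g_0)$.

The **entropy rigidity conjecture** of Gromov, Katok and Besson–Courtois–Gallot asserts that $\operatorname{ent}(g)\ge\operatorname{ent}(g_0)$ for every metric $g$ on $M$, with equality only for locally symmetric metrics. See [BCG96, Question 5] and [CF3, Conjecture 1]. The best previous results known to me are these.

* The conjecture holds for surfaces [Ka] and in rank one [BCG95]; see also [Ru] for the Cayley case.
* It holds when $X$ is a product of rank-one spaces of dimension at least three [CF1, BCG07]. The inequality also holds for products of hyperbolic planes [Me].
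* In arbitrary rank, the inequality holds in the conformal class of $g_0$ [BCG91, Kn].
* For most higher-rank spaces, it holds with a non-sharp constant [CF2].

For irreducible $X$ of rank at least two, such as $\mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3)$, it was to my knowledge unknown whether $g_0$ is a local minimizer, even in the $C^\infty$ topology. We settle this local problem.

Call $M$ **split** if it is a product of one or more manifolds $\Gamma_i\backslash X_i$, where $\operatorname{rank}X_i\ge2$ and $\Gamma_i$ is an irreducible lattice in $\operatorname{Isom}_0(X_i)$. Call $M$ **purely higher rank** if it has a split finite cover. This includes every irreducible $M$ of rank at least two. The spaces $X_i$ themselves may be reducible.

**Theorem 1.** Let $(M,g_0)$ be purely higher rank. There is $\varepsilon>0$ with the following property. Let $(N,g)$ be a closed Riemannian $n$-manifold. Let $f:N\to M$ be a homotopy equivalence, or a continuous degree-one map of oriented manifolds, such that
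$$|d_g(x,x')-d_{g_0}(f(x),f(x'))|\le\varepsilon\qquad(x,x'\in N).$$
Then $\operatorname{ent}(g)\ge\operatorname{ent}(g_0)$. Equality holds if and only if $f$ is homotopic to a homothety.

**Corollary 2.** Let $(M,g_0)$ be purely higher rank. If $g$ is a metric on $M$ and $(M,g)$ is sufficiently Gromov–Hausdorff close to $(M,g_0)$, then $\operatorname{ent}(g)\ge\operatorname{ent}(g_0)$. Equality holds only if $g$ is isometric to a constant multiple of $g_0$. In particular, this holds on a $C^0$-neighborhood of $g_0$.

Both results follow from a quantitative statement. Suppose $f:N\to M$ is surjective on fundamental groups. Let $\hat N$ be the associated cover with deck group $\Gamma$, with distance $\hat d$ and volume growth rate $\hat h\le h(g)$. We also write $f:\hat N\to X$ for the equivariant lift, and $d_0$ for the distance on $X$.

**Theorem 3.** Let $M$ be split. There are $\varepsilon,c>0$ with the following property. Suppose $N$ is closed and oriented, $f:N\to M$ has degree one, $\hat h<h_0$, and
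$$\hat d(x,x')\le(1+\varepsilon)\,d_0(f(x),f(x'))+\varepsilon\qquad(x,x'\in\hat N).\tag{1.1}$$
Then $f$ is homotopic to a $C^1$ map $F$ with $|dF|\le2\sqrt n$ and
$$\operatorname{Vol}(N,g)-\operatorname{Vol}(M,g_0)\ \ge\ c\int_N\operatorname{dist}(dF,\mathrm{SO})^2 .$$

Here $\mathrm{SO}$ is the set of orientation-preserving linear isometries $T_xN\to T_{F(x)}M$. Tensors carry the Hilbert–Schmidt norm.

The global conjecture is not proved here. The constants depend on $(M,g_0)$. Some restriction on factors is necessary for the equality statement, because a hyperbolic surface factor can be deformed without changing $\operatorname{ent}$.

### Method and credit

Our argument loosely resembles the scheme by which Maity [Ma], building on Gursky–Viaclovsky [GV], proves that space forms locally minimize $\int|R|^p$. One fixes a slice transverse to the diffeomorphisms, splits the second variation into non-interacting pieces, proves coercivity by Bochner identities and spectral estimates, and absorbs the remainder.

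In higher rank no Taylor expansion of the entropy is available, so we work with a Jacobian.

* The analogue of the slice is a barycenter map. It is a variant of the constructions of Besson–Courtois–Gallot [BCG95] and Burago–Ivanov [BI].
* The splitting is into even and odd functions under reversal of geodesics.
* The Jacobian has one quadratic term of the wrong sign. A Bochner-type identity controls its high frequencies.
* Its low frequencies are controlled by Lemma 5, the main new ingredient. That lemma combines the Courant–Lebesgue logarithmic averaging trick with mixing along two-dimensional flats, in the spirit of the higher-rank trick of Katok–Spatzier [KSp].

## 2. Preliminaries

Until Section 6, $M$ is split. Constants $C$ depend only on $(M,g_0)$, unless a subscript indicates otherwise.

### The Poisson kernel

Write $X=G/K$, where $G=\operatorname{Isom}_0(X)$ and $K$ fixes $o$. Let $G=KAU$ be an Iwasawa decomposition and $L$ the centralizer of $A$ in $K$. Put $Q=LAU$, and let $\Theta=G/Q$ be the Furstenberg boundary. Let $H_0\in\mathfrak a$ be the unit vector in the direction dual to the half-sum of the positive roots. Put $a_t=\exp(tH_0)$.

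The map $zL\mapsto(zo,zQ)$ identifies $G/L$ with $X\times\Theta$. For $H\in\mathfrak a$, set $v_H(zL)=z_*H\in T_{zo}X$, and write $v=v_{H_0}$.

Let $\nu_y$ be the probability measure on $\Theta$ invariant under the stabilizer of $y\in X$. The Poisson kernel is
$$P(y,\theta)=\frac{d\nu_y}{d\nu_o}(\theta)=e^{h_0b(y,\theta)},$$
where $-b$ is a Busemann function. We use the following standard facts, with all derivatives taken in $y$:
$$\Delta P=0,\qquad \nabla b=v,\qquad \nabla^2b=-\big(-R(\cdot,v)v\big)^{1/2},$$
$$b(\gamma y,\gamma\theta)=b(y,\theta)+b(\gamma o,\gamma\theta)\qquad(\gamma\in G).\tag{2.1}$$

Define the $G$-invariant symmetric tensor
$$\Psi=\frac{\nabla^2P}{h_0P}=h_0\,v\otimes v+\nabla^2b .$$
Then
$$\operatorname{tr}\Psi=0,\qquad\int v\,d\nu_y=0,\qquad\int\Psi\,d\nu_y=0,\qquad\int v\otimes v\,d\nu_y=\frac1nI.\tag{2.2}$$
The first identity is harmonicity of $P$. The next two follow by differentiating $\int P\,d\nu_o=1$. For the last, the component of $v$ in the $j$-th irreducible factor has squared length $h_j^2/h_0^2=n_j/n$, and Schur's lemma applies.

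The Lichnerowicz Laplacian $\Delta_{\mathrm L}$ on symmetric two-tensors is $\nabla^*\nabla$ plus a symmetric curvature endomorphism. When the Ricci tensor is parallel, $\Delta_{\mathrm L}\nabla^2=\nabla^2\Delta$ on functions [Li]. Hence
$$\Delta_{\mathrm L}(P\Psi)=0.\tag{2.3}$$

### The Weyl chamber flow

Let $Y=\Gamma\backslash G$ and $\Omega=Y/L=\Gamma\backslash(X\times\Theta)$. The measure $dm=d\nu_y\,d\mathrm{vol}(y)$ on $\Omega$ is induced by Haar measure.

The *leaves* of $\Omega$ are the images of the sets $X\times\{\theta\}$. The divergence of a leafwise vector field $Z$ with respect to $m$ is
$$\operatorname{Div}Z=P^{-1}\operatorname{div}_y(PZ).$$
The fields $v_H$ generate the right action of $A$ and are divergence free. We write $\psi^H(z)=\psi(z\exp H)$, and abbreviate $\psi^{tH_0}$ to $\psi^t$.

The longest Weyl element sends $H_0$ to $-H_0$. Right multiplication by a representative in $K$ gives an involution $\iota$ of $\Omega$. It preserves each fiber of $\Omega\to M$ together with its measure $\nu_y$. It satisfies $v\circ\iota=-v$ and reverses the flow of $v$.

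Call a function *even* if $\psi\circ\iota=\psi$, and *odd* if $\psi\circ\iota=-\psi$. The formula for $\nabla^2b$ shows that **$\Psi$ is even**.

Each $X_i$ has rank at least two. We can therefore choose a unit vector $H_1\in\mathfrak a$ whose component in each $X_i$ is nonzero and orthogonal to that of $H_0$. The plane $\mathfrak b=\operatorname{span}(H_0,H_1)$ projects injectively to each of these factors.

There are $\kappa>0$ and $k\ge1$ such that, for smooth $\varphi,\psi$ on $Y$ with $\int\psi=0$,
$$\Big|\int_Y\varphi\,\psi^H\Big|\le Ce^{-\kappa|H|}\|\varphi\|_{C^k}\|\psi\|_{C^k}\qquad(H\in\mathfrak b).\tag{2.4}$$
For an irreducible lattice this is exponential mixing, which follows from the strong spectral gap; see [KSa, p. 285], [KSp] and [BEG, §1.1]. For a product, apply it to one factor at a time.

## 3. The divergence equation

A continuous leafwise field $Z$ is a **primitive** of $\psi\in C^\infty(\Omega)$ if there are smooth leafwise fields $Z_j$ such that $Z_j\to Z$ and $\operatorname{Div}Z_j\to\psi$ uniformly.

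**Lemma 4.** Every smooth $\psi$ with $\int\psi\,dm=0$ has a primitive $Z_\psi$, depending linearly on $\psi$, such that
$$\|Z_\psi\|_\infty\le C\|\psi\|_{C^k},\qquad\lim_{s\to+\infty}\|Z_{\psi^{-s}}\|_\infty=0.$$

*Proof.* We first recall the equidistribution of expanding horospheres [KM]. There is $\kappa'>0$ such that, for $\xi\in C_c^\infty(U)$ and $t\ge0$,
$$\sup_{z\in Y}\Big|\int_U\psi(zua_{-t})\xi(u)\,du\Big|\le C_\xi e^{-\kappa't}\|\psi\|_{C^k}.\tag{3.1}$$

This follows from (2.4) by Margulis's thickening argument. Reduce to $\xi$ of small support by a partition of unity. Let $\xi_\tau$ be a probability bump of radius $\tau$ in the opposite parabolic subgroup $Q^-$. Apply (2.4) to the function $\varphi(zuq)=\xi(u)\xi_\tau(q)$. Conjugation by $a_t$ does not expand $Q^-$, so the left side of (3.1) is at most
$$C_\xi(\tau+\tau^{-p}e^{-\kappa t})\|\psi\|_{C^k}$$
for a fixed $p$. Now take $\tau$ proportional to $e^{-\kappa t/(p+1)}$.

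Let $\zeta:Y\to\mathfrak a\oplus\mathfrak u$ be smooth, with $\zeta(zl)=\operatorname{Ad}(l)^{-1}\zeta(z)$ for $l\in L$. Such a map defines a leafwise field on $\Omega$. If $\zeta=\sum\zeta^jE_j$ in a basis of left-invariant fields, its divergence is $\sum E_j\zeta^j$.

Fix a probability density $\xi\in C_c^\infty(U)$ invariant under conjugation by $L$. Define
$$\begin{aligned}
\psi_t(z)&=\int_U\psi(zua_{-t})\,\xi(u)\,du,\\
\zeta_t(z)&=\int_U\psi(zua_{-t})\,\operatorname{Ad}(u)H_0\ \xi(u)\,du,\\
\zeta_*(z)&=\int_0^1\!\!\int_U\psi\big(z\exp(\tau\log u)\big)\,\log u\ \xi(u)\,du\,d\tau.
\end{aligned}$$
The last two have the required $L$-equivariance. Differentiation gives
$$\operatorname{Div}\zeta_t=-\partial_t\psi_t,\qquad\operatorname{Div}\zeta_*=\psi_0-\psi.$$
By (3.1), both $\psi_t$ and $\zeta_t$ are uniformly $O(e^{-\kappa't}\|\psi\|_{C^k})$. Thus
$$Z_\psi=-\zeta_*+\int_0^\infty\zeta_t\,dt$$
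is a primitive with the stated bound.

Replacing $\psi$ by $\psi^{-s}$ replaces $\zeta_t$ by $\zeta_{t+s}$, so the last integral tends uniformly to zero. The inner integral defining $\zeta_*$ remains bounded. By (3.1), it tends uniformly to zero for each fixed $\tau>0$. Dominated convergence in $\tau$ finishes the proof. ∎

The next lemma is the only step that needs higher rank.

**Lemma 5.** Let $\psi$ be smooth and even, with mean zero, and let $\delta>0$. Then $\psi$ has a primitive $Z+\chi v$, where $\chi$ is smooth and odd and $\|Z\|_{L^2}\le\delta$.

*Proof.* For $t>0$, put
$$\chi_t=\int_0^t(\psi^s-\psi^{-s})\,ds.$$
Since $\psi^s\circ\iota=\psi^{-s}$, this function is odd. Also
$$\operatorname{Div}(\chi_tv)=\psi^t+\psi^{-t}-2\psi.$$

Next, join $tH_0$ to $-tH_0$ by a semicircle in $\mathfrak b$. Set $H(\alpha)=\cos\alpha\,H_0+\sin\alpha\,H_1$ and
$$W_t=t\int_0^\pi\psi^{tH(\alpha)}\,v_{H'(\alpha)}\,d\alpha .$$
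Then $\operatorname{Div}W_t=\psi^{-t}-\psi^t$. Consequently
$$Z_{\psi^{-t}}-\tfrac12W_t-\tfrac12\chi_tv\tag{3.2}$$
is a primitive of $\psi$.

Average (3.2) over $t\in[R,R^2]$ with the probability measure $dt/(t\log R)$. The result is again a primitive of $\psi$. By Lemma 4, the average of the first term tends uniformly to zero as $R\to\infty$.

In polar coordinates on $\mathfrak b$, the average of $W_t$ is
$$\overline W=\int_{\mathfrak b}\psi^H\,v_{q(H)}\,dH .$$
Here $q:\mathfrak b\to\mathfrak b$ is supported in half of the annulus $R\le|H|\le R^2$, where $|q(H)|=1/(|H|\log R)$. Hence $\|q\|_{L^2(\mathfrak b)}^2=\pi/\log R$.

The correlation $c_\psi(H)=\int\psi\,\psi^H\,dm$ is integrable on $\mathfrak b$ by (2.4). Since $\langle v_H,v_{H'}\rangle=\langle H,H'\rangle$, Young's inequality gives
$$\|\overline W\|_{L^2}^2=\iint\langle q(H),q(H')\rangle\,c_\psi(H-H')\,dH\,dH'\le\frac{\pi\|c_\psi\|_{L^1(\mathfrak b)}}{\log R}.$$
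Take $R$ large. Let $Z$ be the average of the first two terms of (3.2), and let $\chi$ be the average of $-\chi_t/2$. ∎

For a smooth symmetric two-tensor $T$ on $M$, put $\psi_T=\langle T,\Psi\rangle$. This is an even function of mean zero.

**Proposition 6.** For every $\delta>0$ there is $C_\delta$ such that each $\psi_T$ has a primitive $Z+\chi v$ with $\chi$ smooth and odd, and
$$\|Z\|_{L^2}\le\delta\|T\|_{L^2},\qquad\|Z\|_\infty+\|\chi\|_\infty\le C_\delta\|T\|_\infty.$$

*Proof.* For $\Lambda\ge1$, write $T=T'+T''$, where $T'$ is the projection onto the eigenspaces of $\Delta_{\mathrm L}$ with eigenvalue at most $\Lambda$. Solve $\Delta_{\mathrm L}V=T''$ in the orthogonal complement of these eigenspaces. Then
$$\|V\|_{H^1}\le C\Lambda^{-1/2}\|T\|_{L^2},\qquad\|V\|_{C^1}\le C_\Lambda\|T\|_\infty.$$
The first bound follows from the spectral theorem and $\|V\|_{H^1}^2\le\langle\Delta_{\mathrm L}V,V\rangle_{L^2}+C\|V\|_{L^2}^2$. The second follows from the elliptic $W^{2,p}$ estimate with $p>n$.

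In a local orthonormal frame $(e_i)$, define
$$Z''=P^{-1}\sum_i\Big(\langle V,\nabla_{e_i}(P\Psi)\rangle-\langle\nabla_{e_i}V,P\Psi\rangle\Big)e_i.$$
The tensors $\Psi$ and $P^{-1}\nabla(P\Psi)$ are $G$-invariant. Thus $Z''$ descends to $\Omega$ and satisfies $|Z''|\le C(|V|+|\nabla V|)$. Green's identity and (2.3) give $\operatorname{Div}Z''=\psi_{T''}$. Fix $\Lambda$, depending only on $\delta$, so that $\|Z''\|_{L^2}\le\frac\delta2\|T\|_{L^2}$.

Now write $T'=\sum_{j=1}^dc_jT_j$ in a fixed orthonormal basis of smooth eigentensors. We have $|c_j|\le\|T\|_{L^2}\le C\|T\|_\infty$. Apply Lemma 5 to each $\psi_{T_j}$ with $\delta/(2d)$ in place of $\delta$. Adding the corresponding linear combination of primitives to $Z''$ proves the proposition. ∎

## 4. The barycenter slice

Assume the hypotheses of Theorem 3, with $\varepsilon\le1$ still to be chosen. We write $o(1)$ for quantities bounded by a function of $\varepsilon$ that tends to zero with $\varepsilon$ and depends only on $(M,g_0)$.

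### Step 1. A family of 1-Lipschitz functions

Choose $s\in(\hat h,h_0)$ and $x_0\in\hat N$. Smoothing the distance function gives a smooth $\sigma$ on $\hat N$ with
$$|\sigma-s\,\hat d(x_0,\cdot)|\le1,\qquad|\nabla\sigma|\le h_0.$$
Define
$$\beta(x,\theta)=\frac1{h_0}\log\sum_{\gamma\in\Gamma}e^{-\sigma(\gamma^{-1}x)}P(\gamma o,\theta).$$

Since $s>\hat h$, the sum has finite $\nu_o$-integral. Its terms at $x$ and $x'$ differ by a factor of at most $e^{h_0\hat d(x,x')}$. For $\theta$ in a $\Gamma$-invariant set of full measure, the series and its gradient therefore converge locally uniformly in $x$. For these $\theta$, the function $\beta(\cdot,\theta)$ is $C^1$ and
$$|\nabla\beta|\le1.$$

The function $\beta(x,\cdot)$ is bounded below and $e^{h_0\beta(x,\cdot)}$ is integrable, so $\beta(x,\cdot)\in L^1(\nu_o)$. By (2.1),
$$\beta(\gamma x,\gamma\theta)=\beta(x,\theta)+b(\gamma o,\gamma\theta)\qquad(\gamma\in\Gamma).$$

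### Step 2. Comparison with Busemann functions

For $x\in\hat N$, put $p=f(x)$ and define the harmonic function
$$\mathcal H_x(y)=\int\big(\beta(x,\theta)-b(p,\theta)\big)\,d\nu_y(\theta).$$

**Lemma 7.** On the unit ball about $p$, we have $|\nabla\mathcal H_x|+|\nabla^2\mathcal H_x|=o(1)$.

*Proof.* Put
$$\bar\beta(y,\theta)=\inf_{x'\in\hat N}\big[\beta(x',\theta)+(1+\varepsilon)\,d_0(f(x'),y)\big].$$
By (1.1), $|\bar\beta(f(x),\theta)-\beta(x,\theta)|\le\varepsilon$. The function $\bar\beta$ is $(1+\varepsilon)$-Lipschitz in $y$. Thus $\bar w=\bar\beta-b$ descends to an integrable function on $\Omega$ that is 3-Lipschitz along leaves.

The flow of $v$ preserves $m$, so $\int\langle\nabla\bar w,v\rangle\,dm=0$. Therefore
$$\int|\nabla\bar w|^2\,dm=\int\big(|\nabla\bar\beta|^2-1\big)\,dm\le C\varepsilon.$$
Lemma 4 and integration by parts now give, for smooth $\psi$ of mean zero,
$$\Big|\int\bar w\,\psi\,dm\Big|=\Big|\int\langle\nabla\bar w,Z_\psi\rangle\,dm\Big|\le C\sqrt\varepsilon\,\|\psi\|_{C^k}.\tag{4.1}$$

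Let $d_0(p,y)\le2$. Let $\xi$ be a standard probability bump on $X$ of radius $\tau$ about $p$, with $\tau$ smaller than the injectivity radius of $M$. The function
$$\psi(y',\theta)=\xi(y')\,\frac{P(y,\theta)-P(p,\theta)}{P(y',\theta)}$$
defines a mean-zero function on $\Omega$ with $\|\psi\|_{C^k}\le C\tau^{-n-k}$. Apply (4.1), and then replace $\bar w(y',\theta)$ by $\beta(x,\theta)-b(p,\theta)$. This gives
$$|\mathcal H_x(y)-\mathcal H_x(p)|\le C\sqrt\varepsilon\,\tau^{-n-k}+6\tau+2\varepsilon.$$
For $\tau=\varepsilon^{1/(2n+2k+2)}$, the right side is $o(1)$. Interior estimates for harmonic functions finish the proof. ∎

### Step 3. The map $F$

Consider the $\Gamma$-invariant function on $\hat N\times X$ given by
$$\Phi(x,y)=\int\big(b(y,\theta)-\beta(x,\theta)\big)\,d\nu_y(\theta).$$
Using (2.2), $\nabla P=h_0Pv$ and $\nabla(Pv)=P\Psi$, we obtain
$$\nabla_y\Phi=h_0\int(b-\beta)\,v\,d\nu_y,\qquad\nabla_y^2\Phi=\frac{h_0}n\Big(I-n\int(\beta-b)\,\Psi\,d\nu_y\Big).\tag{4.2}$$

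We have $\Phi(x,\cdot)=\mathcal G_p-\mathcal H_x$, where
$$\mathcal G_p(y)=\int\big(b(y,\theta)-b(p,\theta)\big)\,d\nu_y(\theta).$$
The same computation shows that $\nabla\mathcal G_p(p)=0$ and $\nabla^2\mathcal G_p(p)=\frac{h_0}nI$. The functions $\mathcal G_p$ are translates of one another under $G$. There is therefore a fixed $r_0\in(0,1)$ such that $\nabla^2\mathcal G_p\ge\frac{h_0}{2n}I$ on the $r_0$-ball about $p$.

By Lemma 7, for small $\varepsilon$ the Hessian of $\Phi(x,\cdot)$ is at least $\frac{h_0}{4n}I$ on this ball, and its gradient at $p$ is $o(1)$. It has a unique critical point $F(x)$ in the ball, and $d_0(F(x),f(x))=o(1)$.

Uniqueness and the implicit function theorem show that $F$ is equivariant and $C^1$. It descends to a map $F:N\to M$, homotopic to $f$ along geodesics.

From now on, $v$ and $\Psi$ are evaluated at $(F(x),\theta)$, and $d\nu$ means $d\nu_{F(x)}(\theta)$. Define
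$$w(x,\theta)=\beta(x,\theta)-b(F(x),\theta),\qquad\eta=\nabla_xw=\nabla\beta-dF^*v,$$
$$B(x)=n\int w\,\Psi\,d\nu,\qquad S(x)\xi=n\int\langle\nabla\beta,\xi\rangle\,v\,d\nu\quad(\xi\in T_xN),$$
where $dF^*$ is the adjoint of $dF$.

Differentiating $\nabla_y\Phi(x,F(x))=0$ gives the first relation below. The second follows from (2.2). The third follows from (4.2), because $\nabla_y^2\Phi(x,F(x))=\frac{h_0}nI+o(1)$.
$$(I-B)\,dF=S,\qquad\operatorname{tr}B=0,\qquad\|B\|_\infty=o(1).\tag{4.3}$$
We take $\varepsilon$ small enough that $\|B\|_\infty\le\frac12$.

## 5. Proof of Theorem 3

### Step 1. Pointwise estimates

By (2.2), $S^*v$ is the $L^2(\nu)$-orthogonal projection of $\nabla\beta$ onto the linear functions of $v$. Hence
$$1-\frac{|S|^2}n=\int\big(1-|\nabla\beta|^2\big)\,d\nu+\int|\nabla\beta-S^*v|^2\,d\nu .\tag{5.1}$$
Both terms on the right are nonnegative. So $|S|\le\sqrt n$, $|dF|\le2\sqrt n$ and $|\eta|\le C$.

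Put $e=1-\det S$. The arithmetic–geometric mean inequality gives
$$\det S\le(|S|^2/n)^{n/2}\le|S|^2/n.$$
Thus $e\ge0$, and the right side of (5.1) is at most $e$.

We also have $\operatorname{dist}(S,\mathrm{SO})^2\le8ne$. If $e\ge\frac12$, this follows from $|S|\le\sqrt n$. If $e<\frac12$, the singular values $s_i$ of $S$ satisfy
$$\sum(s_i-1)^2\le\sum(s_i^2-1-2\log s_i)\le-2\log(1-e)\le4e.$$

Let $J=\det dF=\det S/\det(I-B)$. Since $B$ is traceless,
$$|1-J-e|\le C|B|^2.\tag{5.2}$$

Set
$$q=e+|B|^2,\qquad E=\int_Nq.$$
Since $dF-S=B\,dF$, the preceding estimates give
$$|1-J|+\operatorname{dist}(dF,\mathrm{SO})^2+\int|\eta|^2\,d\nu+\int\big(1-|\nabla\beta|^2\big)\,d\nu\le Cq.\tag{5.3}$$

The map $F$ has degree one, so (5.2) yields
$$\operatorname{Vol}(N)-\operatorname{Vol}(M)=\int_N(1-J)\ge E-C_1\int_N|B|^2,\tag{5.4}$$
where $C_1$ depends only on $n$. It remains to show that $\int|B|^2$ is a small fraction of $E$.

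### Step 2. The good set

Let $N_0$ be the Borel set of points $x\in N$ with $J(x)\ge\frac12$ and $F^{-1}(F(x))=\{x\}$. We claim that
$$\operatorname{Vol}(N\setminus N_0)\le CE.\tag{5.5}$$

By (5.3), the set $\{J<\frac12\}$ has volume at most $CE$. Let $\mu(y)=\#F^{-1}(y)$, which is at least one for every $y\in M$. The area formula gives
$$\int_{\{\mu\ge2\}}\mu\le2\int_M(\mu-1)=2\int_N(|J|-J)\le CE.$$
By the area formula again, the set where $J\ge\frac12$ and $\mu\circ F\ge2$ has volume at most $CE$. This proves (5.5).

### Step 3. Stokes' formula

Let $\operatorname{adj}(dF):T_{F(x)}M\to T_xN$ be the adjugate, which equals $J\,dF^{-1}$ when $J\ne0$. If $W$ is a primitive of $\psi$, then
$$\int_N\!\int w\,\psi\,J\,d\nu=-\int_N\!\int\langle\eta,\operatorname{adj}(dF)W\rangle\,d\nu,\tag{5.6}$$
where $\psi$ and $W$ are evaluated at $(F(x),\theta)$.

To see this, first let $W$ be smooth and $\psi=\operatorname{Div}W$. By a partition of unity, we may assume that $W$ is supported over a small ball in $M$, which we lift to $X$. For fixed $\theta$, let $\alpha_\theta$ be the contraction of the volume form of $X$ with $P(\cdot,\theta)W(\cdot,\theta)$. Then $d\alpha_\theta=P\psi\,d\mathrm{vol}$. The map $F:\hat N\to X$ is proper, so
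$$\int_{\hat N}w\,F^*d\alpha_\theta=-\int_{\hat N}dw\wedge F^*\alpha_\theta.$$
Integrating against $\nu_o$ gives (5.6). The general case follows by uniform approximation, since $w$ is integrable and $\eta$ and $dF$ are bounded.

### Step 4. Testing $B$

Fix $\delta>0$ and a smooth symmetric two-tensor $T$ on $M$. Apply (5.6) to $\psi_T$ and the primitive $Z+\chi v$ of Proposition 6. The left side equals $\frac1n\int_N\langle B,T\circ F\rangle J$. We estimate the two contributions to the right side.

*The contribution of $Z$.* On $N_0$, the map $F$ is injective and $J\ge\frac12$. Hence $\int_{N_0}\int|Z|^2d\nu\le2\|Z\|_{L^2}^2$. Use Cauchy–Schwarz and (5.3) on $N_0$, and (5.5) on its complement. The contribution is at most
$$C\sqrt E\,\|Z\|_{L^2}+CE\,\|Z\|_\infty.$$

*The contribution of $\chi v$.* The adjugate and the adjoint agree on $\mathrm{SO}$, and $dF$ is bounded. Therefore
$$|\operatorname{adj}(dF)-dF^*|\le C\operatorname{dist}(dF,\mathrm{SO}).$$
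Expanding $|\nabla\beta|^2=|dF^*v+\eta|^2$ gives
$$2\langle\eta,dF^*v\rangle=\big(1-|dF^*v|^2\big)-\big(1-|\nabla\beta|^2\big)-|\eta|^2.$$
Together with (5.3), these show that
$$\langle\eta,\operatorname{adj}(dF)v\rangle=\tfrac12\big(1-|dF^*v|^2\big)+\mathcal R,\qquad\int|\mathcal R|\,d\nu\le Cq.$$
The first term is even on the fiber over $F(x)$, whereas $\chi$ is odd. Their product therefore has zero integral over that fiber. The contribution of $\chi v$ is thus at most $CE\|\chi\|_\infty$.

Combining the two estimates gives
$$\Big|\int_N\langle B,T\circ F\rangle J\Big|\le C\delta\sqrt E\,\|T\|_{L^2}+CC_\delta E\,\|T\|_\infty.\tag{5.7}$$

This inequality extends to bounded Borel tensors $T$. Indeed, approximate $T$ almost everywhere by smooth tensors bounded by $2\|T\|_\infty$. By the area formula, $J=0$ almost everywhere on the preimage of a null set, so dominated convergence applies.

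### Step 5. Absorbing the error

Define $T(F(x))=B(x)$ for $x\in N_0$, and $T=0$ outside $F(N_0)$. Then $\|T\|_\infty\le\|B\|_\infty$, and the left side of (5.7) is
$$\int_{N_0}|B|^2J=\|T\|_{L^2}^2\le CE.$$
Using (5.7) on $N_0$ and (5.5) on its complement, we find
$$\int_N|B|^2\le C_2\big(\delta+C_\delta\|B\|_\infty+\|B\|_\infty^2\big)E,$$
where $C_2$ depends only on $(M,g_0)$.

First choose $\delta=1/(4C_1C_2)$. Then use (4.3) to choose $\varepsilon$ so small that $C_\delta\|B\|_\infty+\|B\|_\infty^2\le\delta$. Both choices are independent of $N$, $g$ and $f$. Now (5.4) and (5.3) give
$$\operatorname{Vol}(N)-\operatorname{Vol}(M)\ge\frac E2\ge c\int_N\operatorname{dist}(dF,\mathrm{SO})^2.$$
This proves Theorem 3. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Now let $M$ be purely higher rank, and let $f$ be as in Theorem 1. Then $f$ is surjective on fundamental groups.

Choose a split finite cover $M'=\Gamma'\backslash X$ and put $N'=\Gamma'\backslash\hat N$. With suitable orientations, the induced map $f':N'\to M'$ has degree one. In particular, $f:\hat N\to X$ is onto.

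### Lifting the distance estimate

Let $r$ be one tenth of the injectivity radius of $M$, and assume $\varepsilon<r/10$. A path in $\hat N$ of length $\ell\le3r$ starting at $x$ is mapped into the closed $(\ell+\varepsilon)$-ball about $f(x)$. Indeed, this holds in $M$, and balls of that radius lift homeomorphically to $X$.

We claim that
$$\min\{\hat d(x,x'),\,d_0(f(x),f(x'))\}\le r\ \Longrightarrow\ |\hat d(x,x')-d_0(f(x),f(x'))|\le\varepsilon.\tag{6.1}$$

In either case $d_0(f(x),f(x'))\le2r$, so this number equals the corresponding distance in $M$. Join the projections of $x$ and $x'$ by a minimizing geodesic in $N$. Its length is within $\varepsilon$ of $d_0(f(x),f(x'))$. Its lift from $x$ ends at some $\gamma x'$, and $d_0(f(x),\gamma f(x'))\le3r$. Thus $\gamma$ moves $f(x')$ by at most $5r$, which forces $\gamma=1$. This proves (6.1).

Subdivide minimizing geodesics of $X$ and of $\hat N$ into pieces of length at most $r$. By (6.1) and the surjectivity of $f$,
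$$\begin{aligned}
\hat d(x,x')&\le(1+\varepsilon/r)\,d_0(f(x),f(x'))+\varepsilon,\\
d_0(f(x),f(x'))&\le(1+\varepsilon/r)\,\hat d(x,x')+\varepsilon.
\end{aligned}$$
Counting orbit points shows that $\lambda_0=\hat h/h_0$ lies between $(1+\varepsilon/r)^{-1}$ and $1+\varepsilon/r$.

### The inequality

Let $\lambda_0<\lambda<1+2\varepsilon/r$. The metric $\lambda^2g$ has growth rate $\hat h/\lambda<h_0$ on $\hat N$. It satisfies (1.1) with $C\varepsilon$ in place of $\varepsilon$.

For small $\varepsilon$, Theorem 3 applies to $f':(N',\lambda^2g)\to M'$. It gives maps $F_\lambda$ with
$$\lambda^n\operatorname{Vol}(N',g)-\operatorname{Vol}(M',g_0)\ge c\int_{N'}\operatorname{dist}(dF_\lambda,\mathrm{SO})^2,\tag{6.2}$$
where the right side is computed using $\lambda^2g$. Let $\lambda\downarrow\lambda_0$ and divide by the degree of the cover. We obtain
$$\operatorname{ent}(g)\ge\hat h^n\operatorname{Vol}(N,g)\ge\operatorname{ent}(g_0).$$

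### The equality case

We use Lipschitz–volume rigidity: *a 1-Lipschitz map of nonzero degree between closed oriented Riemannian $n$-manifolds of equal volume is an isometry.* See [BCG95, Appendix C], or the statement in [Mar, Theorem 1.1].

Suppose $\operatorname{ent}(g)=\operatorname{ent}(g_0)$. Then $(N',\lambda_0^2g)$ and $M'$ have equal volume, and the left side of (6.2) tends to zero.

The maps $F_\lambda$ are uniformly Lipschitz. A subsequence converges uniformly, and weak-$*$ in $W^{1,\infty}$, to a map $F$ homotopic to $f'$. Measure derivatives using $\lambda_0^2g$. By (6.2),
$$\int_{N'}\big(\|dF_\lambda\|_{\mathrm{op}}-1\big)_+^2\longrightarrow0.$$
The integrand is convex in the derivative. Lower semicontinuity gives $\|dF\|_{\mathrm{op}}\le1$ almost everywhere. Thus $F:(N',\lambda_0^2g)\to M'$ is 1-Lipschitz, and hence an isometry.

Its lift $F:\hat N\to X$ is at bounded distance from $f$. For $\gamma\in\Gamma$, the isometry $\gamma^{-1}F\gamma F^{-1}$ of $X$ therefore has bounded displacement. Since $X$ has no Euclidean factor, this isometry is the identity. So $F$ is $\Gamma$-equivariant and descends to a homothety $N\to M$ homotopic to $f$.

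The converse follows from scale invariance. This proves Theorem 1. ∎

### Proof of Corollary 2

Suppose the Gromov–Hausdorff distance is less than a small number $\varepsilon'$. There is a map $f_0:(M,g)\to(M,g_0)$ that distorts distances by at most $2\varepsilon'$ and has $2\varepsilon'$-dense image.

Choose a finite $\varepsilon'$-net $(x_i)$ in $(M,g)$ and a partition of unity subordinate to the $2\varepsilon'$-balls about its points. Take the centers of mass of the points $f_0(x_i)$ with these weights. This gives a continuous map $f$ within $4\varepsilon'$ of $f_0$. It has distortion at most $10\varepsilon'$ and $6\varepsilon'$-dense image.

The map $f$ is surjective on fundamental groups. To see this, subdivide a loop in $(M,g_0)$ finely, choose approximate preimages of its vertices, and join them by minimizing $g$-geodesics. The image of the resulting loop stays within $C\varepsilon'$ of the original loop, so the two are homotopic.

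The group $\Gamma$ is finitely generated and linear, hence Hopfian by Malcev's theorem. Thus $f_*$ is an isomorphism. Since $M$ is aspherical, $f$ is a homotopy equivalence, and Theorem 1 applies. ∎
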